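\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\hypersetup{hidelinks}
\setlist{nosep,leftmargin=2em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\omega^\omega}
\newcommand{\Pow}{\mathcal P}
\newcommand{\res}{\mathbin{\upharpoonright}}
\newcommand{\cat}{{}^\frown}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}
\begin{center}
{\Large Determinacy of universally Baire sets\\[2pt] from a cut-and-choose game\par}
\end{center}
\begin{center}
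Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that every universally Baire set of reals is determined as soon as the second player has a winning strategy in a single cut-and-choose game of length $\omega$. Universally Baire determinacy therefore follows from the Game Reflection Principle, from an indestructibly weakly compact cardinal, and, under GCH, from ideals on $\omega_2$ and $\omega_3$ with countably closed dense sets. In ZF with small violations of choice, a supercompact $\omega_1$ implies the determinacy of all Suslin and co-Suslin sets. Ikegami and Trang obtained that conclusion using Hod Pair Capturing. The proof uses no Woodin cardinal, no iteration tree, and no fine structure. The players of an open game exchange the first-order theories of small families of sets. The cut-and-choose strategy converts a win in this game into a strategy on the integers. A play defeating that strategy would produce an infinite $\in$-descending sequence of transitive models.
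\end{abstract}

\section{Introduction}

By a real we mean a member of $\R$. A set $A$ of reals is \emph{determined} if one of the players has a winning strategy in the game where I plays the even digits of a real $z$, II plays the odd digits, and I wins when $z\in A$. It is \emph{$\lambda$-universally Baire} if there are trees $T,S$ on $\omega\times\theta$, for some ordinal $\theta$, such that
\[
p[T]=A,\qquad \Vdash_{\Col(\omega,\lambda)}\ p[\check T]=\R\setminus p[\check S].
\]
It is \emph{universally Baire} if this holds for all $\lambda$. The name comes from a topological condition.
\begin{quote}
$(\ast)$ The preimage of $A$ under any continuous map from a space with a regular open base has the Baire property.
\end{quote}
Feng, Magidor, and Woodin proved in ZFC that $(\ast)$ is equivalent to the existence of the trees \cite{FMW}. Guo recently showed that $(\ast)$ yields the trees in ZF alone \cite[Theorem 1.1]{Guo}. We ask when it also yields a winning strategy.

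Let $\kappa\le\lambda$ be uncountable cardinals. The game $\mathcal G(\kappa,\lambda)$ has $\omega$ rounds. In round $k$, Cut plays a function $f_k:[\lambda]^{<\kappa}\to\omega$ and Choose answers with a number $n_k$. Choose wins if every countable subset of $\lambda$ is contained in a member of
\[
\{a\in[\lambda]^{<\kappa}:\ f_k(a)=n_k\text{ for all }k<\omega\}.
\]
This is a variant of the classical cut-and-choose games, for which see \cite{Jech}. We work in ZFC except where ZF is specified.

\begin{theorem}\label{thm:main}
Let $\kappa$ be regular and uncountable, and let $\lambda=2^{2^{<\kappa}}$. If Choose has a winning strategy in $\mathcal G(\kappa,\lambda)$, then every $\lambda$-universally Baire set is determined.
\end{theorem}

The cardinal $\kappa$ may be as small as $\omega_2$.

\begin{theorem}\label{thm:list}
Each of the following implies that all universally Baire sets are determined.
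\begin{enumerate}[label=(\alph*)]
\item $2^{\omega_1}=\omega_2$, $2^{\omega_2}=\omega_3$, and each of $\omega_2,\omega_3$ carries a countably complete proper ideal which contains the bounded sets and whose quotient forcing has a $\sigma$-closed dense subset.
\item $\omega_2$ is generically supercompact by $\sigma$-closed forcing. Equivalently, by \cite{Koenig}, the strong Game Reflection Principle holds.
\item Some regular $\kappa$ is weakly compact in the extension by $\Col(\kappa,2^{2^\kappa})$. This holds if $\kappa$ is indestructibly weakly compact.
\item There is an $\omega_1$-strongly compact cardinal.
\end{enumerate}
\end{theorem}

Our third theorem is set in ZF. There $\omega_1$ is called strongly compact if every $\Pow_{\omega_1}(Z)$ carries a countably complete fine ultrafilter, and supercompact if these ultrafilters can be taken to be normal. Blass's axiom SVC, small violations of choice, asserts that for some set $Y$ every nonempty set is a surjective image of $Y\times\eta$ for some ordinal $\eta$. It holds in models of the form $L(Z)$ and in symmetric extensions of models of ZFC \cite{Blass}.

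\begin{theorem}[ZF]\label{thm:zf}
Assume SVC. If $\omega_1$ is strongly compact, then every set of reals satisfying $(\ast)$ is determined. If $\omega_1$ is supercompact, then every Suslin and co-Suslin set is determined.
\end{theorem}

Feng, Magidor, and Woodin derived universally Baire determinacy from two Woodin cardinals \cite[Theorem 5.4]{FMW}, using the theorem of Martin and Steel \cite{MS}. Neeman showed that one Woodin cardinal suffices; see \cite{Neeman}. These proofs build iteration trees from extenders in $V$, whereas hypothesis (a) is compatible with there being no inaccessible cardinal. Hypotheses such as (a)--(d) have been linked to determinacy through core model theory, as in \cite{JSSS,Steel}. That method proceeds through canonical sets, such as those in $L(\mathbb R)$, rather than starting from an arbitrary universally Baire set. Ikegami and Trang prove the second conclusion of Theorem~\ref{thm:zf} with the inner-model-theoretic hypothesis Hod Pair Capturing in place of SVC \cite{IT}.

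Two ideas below are borrowed. The auxiliary game, and the generic play of it against its mirror image, are modelled on Neeman's games of types \cite{Neeman}. The descending sequence of models recalls the arguments of Martin and Steel for the existence of well-founded branches \cite{MS}. What is new is the replacement of extenders by realizations of theories, together with the recursion of Section~3.

We do not settle whether AD follows in ZF from the statement that all sets of reals satisfy $(\ast)$, a statement which holds in the determinacy model of \cite{LSW}. Nor do we remove SVC from Theorem~\ref{thm:zf}. Remark~\ref{rem:choice} identifies the obstacle.

\paragraph{Why send a theory?}
Put $X=H_\kappa$. A subset of $X$ may be too large to belong to $X$, but the joint theory of fewer than $\kappa$ subsets always belongs to $X$. Someone who receives this theory can choose a family of subsets realizing it. If one member of the original family describes how the sender reacts to later messages, then the receiver now owns a working copy of the sender. We let a winning strategy for an open game and a device for extending nodes of $T$ copy each other in this way, and we read off the integers they produce.

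The family may also contain a code for a transitive model, at an index which the receiver is never told. The receiver then copies that model without noticing. Choose's strategy allows us to insert such a code without changing any of the integers. If the resulting real lies outside $p[T]$, ordinal ranks allow us to insert a code at every step. Each copied model is then an element of the one before, which is impossible.

\section{Realizations and the auxiliary game}

Fix $\kappa$ and $\lambda$ as in Theorem~\ref{thm:main}, and put $X=H_\kappa$. The set $X$ is transitive, $X^\omega\subseteq X$, and $|\Pow(X)|=\lambda=\lambda^{<\kappa}$. The hypothesis on $\mathcal G(\kappa,\lambda)$ is not used in this section.

\subsection{Messages and letters}

A \emph{family} is a sequence $e=\langle e_i:i<\delta\rangle$ of subsets of $X$, where $0<\delta<\kappa$. We set $e_i=\varnothing$ for $i\ge\delta$. Let $\Th(e)$ be the first-order theory of $(X,\in,e_i)_{i<\delta}$, in the language with unary predicates $P_i$ for $i<\delta$. With the usual coding of syntax, $\Th(e)\in X$.

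A \emph{message} is a pair $m=(u,i)$ with $u\in X$ and $i<\kappa$. A family $e$ \emph{realizes} $m$ if $\Th(e)=u$ and $i$ is in the domain of $e$. In that case we write $e(m)=e_i$. A \emph{letter} is a pair $(s,m)$, where $s\in\omega^{<\omega}$ and $m$ is a message. For $B\subseteq X$ put
\[
[s,B]=\{(s,m):\text{some family $e$ realizes $m$ and has }e(m)=B\}.
\]
This is a set of letters, and so is again a subset of $X$.

Let $T$ be a tree on $\omega\times\theta$. Write $s_t\in\omega^{<\omega}$ for the first coordinate of a node $t$, and $t^+$ for the set of its immediate successors. We assume that for every $k<\omega$ there is a node $t$ with $s_t=\langle k\rangle$. This can be arranged by adding terminal nodes, which changes $p[T]$ in no model.

By recursion on the ordinal $\eta$ define, for all $t\in T$,
\[
Y(\eta,t)=\bigcup_{\xi<\eta}[\varnothing,Z(\xi,t)],\qquad
Z(\eta,t)=\bigcup_{t'\in t^+}[s_{t'},Y(\eta,t')].
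\]
The sets $Y(\eta,t)\subseteq X$ increase with $\eta$. Hence there is $\eta^*$ with $Y(\eta^*+1,t)=Y(\eta^*,t)$ for all $t\in T$. Put $Y(t)=Y(\eta^*,t)$ and $Z(t)=Z(\eta^*,t)$. Then
\begin{equation}\label{eq:fixed}
[\varnothing,Z(t)]\subseteq Y(t),\qquad Z(t)=\bigcup_{t'\in t^+}[s_{t'},Y(t')].
\end{equation}

\subsection{The open game}

Let $J$ be one of the players I, II. The game $H(T,J)$ is played between Prover and Refuter. Put $B_0=Y(\varnothing)$. Round $n$ has three parts.
\begin{enumerate}
\item Refuter plays a letter $\ell_n\in B_n$. Call its message $m_n$.
\item A digit $z(n)\in\omega$ is played. Prover plays it if the $n$th digit belongs to $J$, and Refuter plays it otherwise.
\item Prover plays a quadruple $(j,e,s,B_{n+1})$ such that $j\le n$, the family $e$ realizes $m_j$, the sequence $s$ is an initial segment of $z\res(n+1)$, the set $B_{n+1}$ consists of letters, and
\[
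[s,B_{n+1}]\subseteq e(m_j).
\]
\end{enumerate}
Prover wins if some $B_n$ is empty. Refuter wins all infinite plays.

Prover always has a legal quadruple. Indeed, as $\ell_0\in Y(\varnothing)$, there are $\xi$ and a realization $e$ of $m_0$ with $e(m_0)=Z(\xi,\varnothing)$. If $s_t=z\res1$, then $(0,e,s_t,Y(\xi,t))$ is legal. A quadruple which is legal in one round is also legal in all later rounds. The game is open for Prover, so it is determined.

\begin{lemma}\label{lem:refuter}
Suppose Refuter has a winning strategy in $H(T,J)$, and let $G\subseteq\Col(\omega,\lambda)$ be generic over $V$. In $V[G]$, the opponent of $J$ has a strategy on the integers all of whose plays lie outside $p[T]$.
\end{lemma}
\begin{proof}
Families, the sets $[s,B]$, and the sets $Y(\xi,t)$ and $Z(\xi,t)$ are always those of $V$. There are $\lambda$ possible quadruples. In $V[G]$ list them in order type $\omega$, with each appearing infinitely often. The opponent of $J$ simulates a play of $H(T,J)$ as follows. Refuter follows the winning strategy. Prover copies the digits of $J$. In round $n$ he plays the $n$th quadruple on the list if it is legal, and the first legal one otherwise. Every finite position lies in $V$, so the simulation never ends. Every quadruple which becomes legal is eventually played.

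Suppose that the resulting real $z$ belongs to $p[T]$. Let $t_0,t_1,\ldots$ be the nodes along a branch with $s_{t_k}=z\res k$. We find indices $j_k$ and ordinals $\xi_k$ with
\[
\ell_{j_k}\in[\varnothing,Z(\xi_k,t_k)].
\]
Take $j_0=0$; the ordinal $\xi_0$ exists because $\ell_0\in Y(\varnothing)$. Given $j_k$ and $\xi_k$, let $e$ realize $m_{j_k}$ with $e(m_{j_k})=Z(\xi_k,t_k)$. By the definition of this set, the quadruple
\[
\bigl(j_k,\ e,\ z\res(k+1),\ Y(\xi_k,t_{k+1})\bigr)
\]
is legal in all sufficiently late rounds. It is therefore played. Refuter's next letter $\ell_{j_{k+1}}$ belongs to $Y(\xi_k,t_{k+1})$, and hence to $[\varnothing,Z(\xi_{k+1},t_{k+1})]$ for some $\xi_{k+1}<\xi_k$. Thus the $\xi_k$ decrease forever, a contradiction.
\end{proof}

\section{Response functions and the integer strategy}

Suppose now that $\Sigma$ is a winning strategy for Prover in $H(T,J)$. We shall define a strategy for $J$ on the integers. Fix $y\in\R$. The number $y(n)$ is to be played as the $n$th digit whenever that digit does not belong to $J$.

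\subsection{States and agents}

There are two kinds of \emph{state}. Each state is a finite sequence of letters, tagged with its kind.

A \emph{game state} is a sequence $r=\langle\ell_0,\ldots,\ell_{n-1}\rangle$ of letters which Refuter can play in the first $n$ rounds against $\Sigma$, taking her digits from $y$. It determines these $n$ rounds. Put $B(r)=B_n$, and let $w(r)\in\omega^n$ be the sequence of digits played. If $n>0$, let $(j(r),e(r),s(r),B(r))$ be Prover's last quadruple, and let $o(r)$ be the last digit of $w(r)$.

\emph{Tree states} $r$ are defined by recursion on length, together with nodes $t(r)\in T$. We always put
\[
B(r)=Z(t(r)),\qquad w(r)=s_{t(r)},\qquad s(r)=\varnothing,\qquad o(r)=0.
\]
The empty sequence is a tree state, and its node is the root. If $r$ is a tree state and $\ell=(s,m)\in B(r)$, then $r'=r\cat\ell$ is a tree state. Using \eqref{eq:fixed}, choose a node $t(r')\in t(r)^+$ with $s_{t(r')}=s$, and a realization $e(r')$ of $m$ with $e(r')(m)=Y(t(r'))$. Put $j(r')=|r|$, the position of the last letter.

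For either kind of state, $r\cat\ell$ is a state exactly when $\ell\in B(r)$. If $r$ is a nonempty state with messages $m_0,m_1,\ldots$, then $e(r)$ realizes $m_{j(r)}$, and
\begin{equation}\label{eq:legal}
[s(r),B(r)]\subseteq e(r)(m_{j(r)}),\qquad s(r)\subseteq w(r).
\end{equation}
For game states this is a rule of the game. For tree states it follows from \eqref{eq:fixed}.

An \emph{agent} is a pair $\alpha=(r,\langle d_i:i<|r|\rangle)$, where $r$ is a state and each $d_i$ belongs to $\kappa^\omega$. Agents are elements of $X$. An agent inherits its kind, its length, and the values $B,w,s,o,j,e$ from its state. The pairs $(m_i,d_i)$ are its \emph{stored pairs}. For $\ell\in B(\alpha)$ and $d\in\kappa^\omega$, let $\alpha\cat(\ell,d)$ be the agent obtained by appending $\ell$ and $d$. Informally, $d_i$ lists the indices at which the sender of $m_i$ placed its response functions.

\subsection{The recursion}

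Identify $\lambda$ with $\Pow(X)$, and put $I=[\Pow(X)]^{<\kappa}$. Fix a winning strategy for Choose, and write $\Ch(f_0,\ldots,f_k)$ for its answer to $f_0,\ldots,f_k:I\to\omega$. Thus for every sequence $\langle f_k:k<\omega\rangle$ and every countable $b\subseteq\Pow(X)$,
\begin{equation}\label{eq:choose}
(\exists a\in I)\ \bigl[\,b\subseteq a\ \text{ and }\ (\forall k)\ f_k(a)=\Ch(f_0,\ldots,f_k)\,\bigr].
\end{equation}
For each $a\in I$ fix a family $e^a$ enumerating $a\cup\{\varnothing\}$. Let $i_a(B)$ be the least index of $B$ in this family, or $0$ if $B$ does not occur. Put
\[
m_a(B)=(\Th(e^a),i_a(B)).
\]
Any $K\subseteq X$ is read as a function from $X$ to $\omega$: let $K(x)$ be the least $n$ with $(x,n)\in K$, or $0$ if there is none. We identify a function from $X$ to $\omega$ with its graph.

We define \emph{response functions} $L^\alpha_k:X\to\omega$ for all agents $\alpha$, by recursion on $k$. First we fix an abbreviation. Let $\beta$ be an agent other than the empty game agent, and let $K_0,\ldots,K_k\subseteq X$. Put
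\begin{equation}\label{eq:Q}
\begin{gathered}
Q_k(\beta;K_0,\ldots,K_k)=\Ch(f_0,\ldots,f_k),\quad\text{where}\\
f_l(a)=K_l\Bigl(\bigl(s(\beta),m_a(B(\beta))\bigr),\ \bigl\langle i_a(L^\beta_0),\ldots,i_a(L^\beta_{l-1})\bigr\rangle\Bigr).
\end{gathered}
\end{equation}
This expression involves $L^\beta_l$ only for $l<k$.

Now let $\ell\in B(\alpha)$, $d\in\kappa^\omega$, and $\beta=\alpha\cat(\ell,d)$. Write $j=j(\beta)$ and $e=e(\beta)$, and let $(m_j,d_j)$ be the $j$th stored pair of $\beta$. Set
\begin{equation}\label{eq:L}
\begin{aligned}
L^\alpha_0(\ell,\varnothing)&=o(\beta),\\
L^\alpha_{k+1}(\ell,d\res(k+1))&=Q_k\bigl(\beta;e_{d_j(0)},\ldots,e_{d_j(k)}\bigr).
\end{aligned}
\end{equation}
On all other arguments the value is $0$.

To see that this is well defined, verify along the recursion that $L_k^\alpha$ depends only on the state of $\alpha$ and on the restrictions $d_i\res k$. Given this up to $k$, the right side of the second equation uses only the first $k+1$ terms of each sequence stored in $\beta$. In particular it depends on $d$ only through $d\res(k+1)$.

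Let $\alpha_0$ be the empty game agent and $\beta_0$ the empty tree agent. Define
\[
\out_y(k)=Q_k(\beta_0;L^{\alpha_0}_0,\ldots,L^{\alpha_0}_k),\qquad
z_y(n)=\begin{cases}\out_y(2n)&\text{if the $n$th digit belongs to $J$,}\\ y(n)&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:causal}
There is a strategy for $J$ whose plays are exactly the reals $z_y$ for $y\in\R$.
\end{lemma}
\begin{proof}
Let the $n$th digit belong to $J$, and suppose that $y$ and $y'$ agree at the earlier digits of the opponent. We must show that $\out_y(2n)=\out_{y'}(2n)$.

Tree states, and the response functions of tree agents, do not depend on $y$. The game states of length at most $n+1$, with all their data, are the same for $y$ and $y'$. We claim that $L^\alpha_k$ is the same for $y$ and $y'$ whenever $\alpha$ is a game agent of length $p$ and $p+\lfloor k/2\rfloor\le n$. The definition of $L^\alpha_k$ uses game agents $\beta$ of length $p+1\le n+1$, and their functions $L_l^\beta$ for $l\le k-2$. For these $l$ we have $p+1+\lfloor l/2\rfloor\le n$. So the claim follows by induction on $k$. Apply it to $\alpha_0$ and all $k\le2n$.
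\end{proof}

\section{The descending models}

\begin{lemma}\label{lem:prover}
For every $y\in\R$, the real $z_y$ belongs to $p[T]$.
\end{lemma}

Fix $y$, write $z=z_y$ and $\out=\out_y$, and suppose toward a contradiction that $z\notin p[T]$. Call a state or agent \emph{faithful} if its sequence $w$ is an initial segment of $z$. An infinite increasing chain of game states would be an infinite play against $\Sigma$. An infinite increasing chain of faithful tree states would put $z$ in $p[T]$. Hence there is an ordinal-valued function $\rk$ on the faithful states which decreases strictly under proper extension. We apply it also to faithful agents.

\subsection{Worlds and their codes}

Let $\Omega$ be a tuple listing $X$, $z$, $\out$, the set of states, the functions $B,w,s,o,j,e,\rk$ on states, the map $a\mapsto e^a$, the function $\Ch$, and the map $(\alpha,k)\mapsto L^\alpha_k$. Take a limit ordinal $\gamma>\lambda$ with $\Omega\in V_\gamma$. For $\xi<\gamma$ put
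\[
M_\xi=(V_{\gamma+\omega\cdot(\xi+1)},\in,\Omega,\gamma,\xi).
\]
Let $\Theta\subseteq\omega$ be the set of codes of the sentences true in every $M_\xi$. Note that $\Theta\in X$.

A \emph{world} is a transitive model $W$ of $\Theta$ whose interpretation of $X$ is $X$ itself. We write $\xi^W$ for its last constant. A world interprets $z$ and $\out$ correctly, since $\Theta$ specifies each of their values. It computes $\Th(e)$ correctly for its own families. Its states and response functions may differ from the true ones, but it satisfies \eqref{eq:legal}--\eqref{eq:L}, and every other assertion about these objects which holds in all the $M_\xi$.

Let $\alpha$ be an agent of a world $W$. A \emph{code for $(W,\alpha)$} is a subset $C$ of $X$ which is the tagged disjoint union of the following:
\begin{itemize}
\item a relation $E$ on $X$ with $(X,E)\cong(W,\in)$;
\item the satisfaction relation of this copy of $W$, with its constants;
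\item the function taking each $x\in X$ to the point of the copy which represents $x$;
\item the singleton $\{\alpha\}$.
\end{itemize}
As $X^\omega\subseteq X$, the well-foundedness of $E$ is first-order over $(X,\in,C)$. So the assertion that $C$ is a code for some such pair is a single first-order statement about $(X,\in,C,\Theta)$. Assertions made by the coded world about elements of $X$ are also first-order over this structure.

\begin{lemma}[Smaller worlds]\label{lem:hull}
Let $W$ be a world.
\begin{enumerate}[label=(\roman*)]
\item If $W$ contains a code for $(W',\alpha)$, then $W'\in W$.
\item Suppose that, in $W$, $\beta$ is a faithful agent with $\rk(\beta)<\xi^W$. Then $W$ contains a code for a pair $(W',\beta)$ such that, in $W'$, the agent $\beta$ is faithful and $\rk(\beta)\le\xi^{W'}$. Moreover $B(\beta)$ and all the $L^\beta_k$ are the same in $W'$ as in $W$.
\end{enumerate}
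\end{lemma}
\begin{proof}
Since $\gamma>\lambda\ge|X|^+$, every $M_\xi$ satisfies that each well-founded extensional relation on $X$ has a transitive collapse. So does $W$, and (i) follows.

For (ii), work in $W$ and let $\zeta=\rk(\beta)$. The structure $M_\zeta$, defined from the constants of $W$, is a set there. Take an elementary submodel of it which has size $|X|$ and includes $X\cup\{X\}$, and let $W'$ be its transitive collapse. Such a submodel, and a code for $(W',\beta)$, exist in $W$ because the corresponding assertion holds in every $M_\xi$.

For each $\chi\in\Theta$, the sentence saying that $M_{\zeta'}\models\chi$ for all $\zeta'$ below the last constant also belongs to $\Theta$. Hence $W'\models\Theta$. The collapse fixes $X$, its elements, and those subsets of $X$ which lie in the submodel. These include $\beta$, $w(\beta)$, $B(\beta)$, and the $L^\beta_k$. The inequality on the rank follows by elementarity.
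\end{proof}

\subsection{Messages which carry a world}

Let $\psi(C,B,\Lambda,\Theta)$ be the first-order statement about $(X,\in,C,B,\Lambda,\Theta)$ which says the following. The set $C$ is a code for a pair $(W,\alpha)$, and in $W$ the agent $\alpha$ is faithful, $\rk(\alpha)\le\xi^W$, and
\[
B=B(\alpha),\qquad \Lambda=\{(k,x):k<\omega,\ x\in L^\alpha_k\}.
\]
Let $\psi_{\tr}$ be $\psi$ together with the statement that $\alpha$ is a tree agent.

Let $m=(u,i)$ be a message, let $d\in\kappa^\omega$, and let $\varphi$ be a statement with the same four predicates as $\psi$. We say that $(m,d)$ \emph{asserts} $\varphi$ if there are indices $c,l,q$ such that $u$ contains
\begin{itemize}
\item the sentence $\varphi(P_c,P_i,P_l,P_q)$;
\item the sentence $P_q\subseteq\omega$ and, for each $n<\omega$, the sentence $n\in P_q$ or its negation, according as $n\in\Theta$ or not;
\item for each $k<\omega$, the sentence saying that $P_{d(k)}=\{x:(k,x)\in P_l\}$.
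\end{itemize}
This condition is syntactic. For fixed $\varphi$ it is a first-order property of $(m,d)$ over $(X,\in,\Theta)$. We may therefore define, for $n<\omega$, a statement $\psi_n$ as follows. It is $\psi$ together with the statement that $\alpha$ is a game agent of length $n$, each of whose stored pairs asserts $\psi_{\tr}$.

A code determines the sets $B$ and $\Lambda$ for which $\psi$ can hold. So we simply say that a code \emph{satisfies} $\psi_\tr$ or $\psi_n$.

\begin{lemma}[Transport]\label{lem:transport}
Let $\varphi$ be $\psi_\tr$ or some $\psi_n$. Suppose that $(m,d)$ asserts $\varphi$ and that $e$ realizes $m$. Then some entry of $e$ is a code which satisfies $\varphi$, and the pair $(W,\alpha)$ which it codes has
\[
B(\alpha)^W=e(m),\qquad (L^\alpha_k)^W=e_{d(k)}\quad(k<\omega).
\]
\end{lemma}
\begin{proof}
Take $c,l,q$ as in the definition. The second group of sentences gives $e_q=\Theta$. The first sentence then gives $\varphi(e_c,e(m),e_l,\Theta)$. The third group identifies the sections of $e_l$.
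\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Lemma~\ref{lem:prover}]
We construct worlds $W_h$ for $h<\omega$. At stage $h$ we have an agent $\beta$ of $W_h$ and a code $C\in W_h$ for a pair $(W_{h+1},\alpha)$. Write
\[
B'=B(\alpha)^{W_{h+1}},\qquad K_k=(L^\alpha_k)^{W_{h+1}}.
\]
By Lemma~\ref{lem:hull}(i), both $B'$ and $\langle K_k:k<\omega\rangle$ belong to $W_h$. We maintain four conditions.
\begin{enumerate}[label=(\Alph*)]
\item In $W_h$, the agent $\beta$ is faithful and $\rk(\beta)<\xi^{W_h}$.
\item If $h=2n$, then $\beta$ is a tree agent and $C$ satisfies $\psi_n$. If $h=2n+1$, then $\beta$ is a game agent of length $n+1$ whose stored pairs assert $\psi_\tr$, and $C$ satisfies $\psi_\tr$.
\item In $W_h$, $[s(\beta),B(\beta)]\subseteq B'$.
\item In $W_h$, $Q_k(\beta;K_0,\ldots,K_k)=\out(h+k)$ for every $k<\omega$.
\end{enumerate}

To begin, let $W_0=M_\xi$, where $\xi<\gamma$ exceeds the ranks of $\alpha_0$ and $\beta_0$. Put $\beta=\beta_0$, and obtain $C$ by applying Lemma~\ref{lem:hull}(ii) to $\alpha_0$. Then $B'=Y(\varnothing)$ and $K_k=L_k^{\alpha_0}$. Conditions (A) and (B) are immediate, (C) is \eqref{eq:fixed}, and (D) is the definition of $\out$.

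Suppose stage $h$ is given. Put $\varphi=\psi_\tr$ if $h=2n$, and $\varphi=\psi_{n+1}$ if $h=2n+1$.

\emph{Step 1: the world $W_h$ sends a letter.} Work in $W_h$. By (A), Lemma~\ref{lem:hull}(ii) applies to $\beta$; let $C'$ be the resulting code. By (B) it satisfies $\varphi$, and the associated sets are $B(\beta)$ and $\Lambda'=\{(k,x):x\in L^\beta_k\}$. The set
\[
b=\{C',B(\beta),\Lambda',\Theta\}\cup\{L^\beta_k:k<\omega\}
\]
is a countable subset of $\Pow(X)$ in $W_h$. Let $f_0,f_1,\ldots$ be the functions which \eqref{eq:Q} associates with $\beta$ and the $K_k$. By \eqref{eq:choose} and (D), there is $a\supseteq b$ with $f_k(a)=\out(h+k)$ for all $k$. Put
\[
m=m_a(B(\beta)),\qquad \ell=(s(\beta),m),\qquad d(k)=i_a(L^\beta_k).
\]
Every member of $b$ occurs in the family $e^a$, so $(m,d)$ asserts $\varphi$. This family also witnesses that $\ell\in[s(\beta),B(\beta)]$, so $\ell\in B'$ by (C). The choice of $a$ gives
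\begin{equation}\label{eq:values}
K_k(\ell,d\res k)=\out(h+k)\qquad(k<\omega).
\end{equation}

\emph{Step 2: the world $W_{h+1}$ receives it.} Both $\ell$ and $d$ belong to $X$, and hence to $W_{h+1}$. Work in that world. Since $\ell\in B'=B(\alpha)$, we may form the agent $\beta^*=\alpha\cat(\ell,d)$.

We check that $\beta^*$ is faithful. If $h$ is odd, then $\beta^*$ is a tree agent and $w(\beta^*)$ is the first coordinate of $\ell$. This is an initial segment of $z$, by (A) and by \eqref{eq:legal} in $W_h$. If $h=2n$, then $\beta^*$ is a game agent of length $n+1$, and $w(\beta^*)$ is $z\res n$ followed by $o(\beta^*)$. When the $n$th digit belongs to $J$, \eqref{eq:L} and \eqref{eq:values} give
\[
o(\beta^*)=K_0(\ell,\varnothing)=\out(2n)=z(n).
\]
When it does not, every game state of length $n+1$ has last digit $y(n)=z(n)$, and this fact belongs to $\Theta$. So $\beta^*$ is faithful in all cases. It follows that
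\[
\rk(\beta^*)<\rk(\alpha)\le\xi^{W_{h+1}},
\]
which is (A) at stage $h+1$.

\emph{Step 3: the next world.} Still in $W_{h+1}$, let $j=j(\beta^*)$ and $e=e(\beta^*)$, and let $(m_j,d_j)$ be the $j$th stored pair of $\beta^*$. This pair asserts $\varphi$. Indeed, if $h$ is odd, then it is the new pair $(m,d)$. If $h$ is even, then all stored pairs of $\beta^*$ assert $\psi_\tr=\varphi$: the old ones because $C$ satisfies $\psi_n$, and the new one by Step~1.

The family $e\in W_{h+1}$ realizes $m_j$. By Lemma~\ref{lem:transport}, one of its entries is a code $C^*\in W_{h+1}$ for a pair $(W_{h+2},\alpha^*)$. This code satisfies $\varphi$, and
\[
B(\alpha^*)^{W_{h+2}}=e(m_j),\qquad (L_k^{\alpha^*})^{W_{h+2}}=e_{d_j(k)}.
\]
Take $\beta^*$ and $C^*$ as the data for stage $h+1$. We have just verified (B). Condition (C) is \eqref{eq:legal} in $W_{h+1}$. Finally, \eqref{eq:L} in $W_{h+1}$ and \eqref{eq:values} give
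\[
Q_k\bigl(\beta^*;e_{d_j(0)},\ldots,e_{d_j(k)}\bigr)=K_{k+1}(\ell,d\res(k+1))=\out(h+1+k),
\]
which is (D).

The construction therefore continues through all finite stages. By Lemma~\ref{lem:hull}(i), $W_{h+1}\in W_h$ for every $h$. This contradicts Foundation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T,S$ witness that $A$ is $\lambda$-universally Baire. Suppose that Refuter wins both $H(T,\mathrm I)$ and $H(S,\mathrm{II})$. By Lemma~\ref{lem:refuter}, after forcing with $\Col(\omega,\lambda)$ player II has a strategy avoiding $p[T]$, and player I has one avoiding $p[S]$. Playing them against each other gives a real in neither projection, a contradiction.

So Prover wins one of the two games. If he wins $H(T,\mathrm I)$, then Lemmas~\ref{lem:causal} and~\ref{lem:prover} give a strategy for I whose plays lie in $p[T]=A$. If he wins $H(S,\mathrm{II})$, they give a strategy for II whose plays lie in $p[S]$, which is disjoint from $A$.
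\end{proof}

\section{Consequences with and without choice}

The second tree entered only in the last proof. For a single tree, Lemmas~\ref{lem:refuter}, \ref{lem:causal}, and~\ref{lem:prover} give the following.

\begin{corollary}[One collapse for all trees]
Assume the hypothesis of Theorem~\ref{thm:main}, and let $T$ be a tree on $\omega\times\theta$ for any ordinal $\theta$. Either I has a winning strategy for $p[T]$ in $V$, or $\Col(\omega,\lambda)$ forces that II has a winning strategy for $p[T]$.
\end{corollary}

To apply Theorem~\ref{thm:main} we need strategies for Choose. The following way of obtaining them is standard.

\begin{lemma}\label{lem:closed}
Suppose that a $\sigma$-closed forcing $\mathbb P$ forces $\dot U$ to be an ultrafilter on $\Pow(D)^V$ which is closed under countable intersections. There is a strategy which answers successive functions $f_k:D\to\omega$ by numbers $n_k$, in such a way that some condition forces $\bigcap_kf_k^{-1}\{n_k\}\in\dot U$. If $D=[\lambda]^{<\kappa}$ and $\dot U$ is forced to be fine, then this strategy wins $\mathcal G(\kappa,\lambda)$.
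\end{lemma}
\begin{proof}
Choose decreasing conditions $p_k$ and numbers $n_k$ with $p_k\Vdash f_k^{-1}\{n_k\}\in\dot U$. A lower bound of the $p_k$ forces the intersection into $\dot U$. In the fine case it also forces $\{a:b\subseteq a\}\in\dot U$ for each countable $b\subseteq\lambda$, so these two sets meet.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
(a) Take $\kappa=\omega_2$, so that $\lambda=\omega_3$. Apply Lemma~\ref{lem:closed} to the generic ultrafilters for the two ideals. We obtain strategies $\sigma_2$ on $\omega_2$ and $\sigma_3$ on $\omega_3$ for which the final intersection is always unbounded. For $0<\alpha<\omega_3$ fix a surjection $g_\alpha:\omega_2\to\alpha$.

Suppose Cut has played $f_0,\ldots,f_k$ in $\mathcal G(\omega_2,\omega_3)$. Let $h_k(\alpha)$ be the answer of $\sigma_2$ to the functions $\xi\mapsto f_l(g_\alpha[\xi])$ for $l\le k$, and put $h_k(0)=0$. Choose plays the answer $n_k$ of $\sigma_3$ to $h_0,\ldots,h_k$. Let $b\subseteq\omega_3$ be countable. There is $\alpha>\sup b$ with $h_k(\alpha)=n_k$ for all $k$. For unboundedly many $\xi<\omega_2$ we then have $f_k(g_\alpha[\xi])=n_k$ for all $k$. If $\xi$ is large enough, then $b\subseteq g_\alpha[\xi]$. So Choose wins.

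(b) Take $\kappa=\omega_2$ and $\lambda=2^{2^{\omega_1}}$. By hypothesis, some $\sigma$-closed forcing adds an elementary embedding $j:V\to M$, with $M$ transitive and critical point $\omega_2$, such that $j(\omega_2)>\lambda$ and $j[\lambda]\in M$. Lemma~\ref{lem:closed} applies to
\[
U=\{E\in\Pow([\lambda]^{<\omega_2})^V:j[\lambda]\in j(E)\}.
\]

(c) Here $\kappa$ is inaccessible in $V$, so $\lambda=2^\kappa$. The collapse adds no sequences of length less than $\kappa$. In the extension, $\Pow([\lambda]^{<\kappa})^V$ is therefore a $\kappa$-complete field of sets of size $\kappa$. The sets $\{a:b\subseteq a\}$, for $b\in[\lambda]^{<\kappa}$, generate a proper $\kappa$-complete filter in it. By weak compactness this filter extends to a $\kappa$-complete ultrafilter. Apply Lemma~\ref{lem:closed}.

(d) If $\nu$ is $\omega_1$-strongly compact, then $[\lambda]^{<\nu}$ carries a countably complete fine ultrafilter for every $\lambda\ge\nu$ \cite{BM}. Take $\kappa=\nu^+$ and apply Lemma~\ref{lem:closed} with the trivial forcing.
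\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zf}]
Work in ZF with SVC, and assume that $\omega_1$ is strongly compact. We show that every universally Baire set $A$ is determined. By Guo's theorem, this covers every set satisfying $(\ast)$.

Let $Y$ witness SVC. Let $\rho$ be the least nonzero ordinal which is not a surjective image of $Y\times\omega$, and let $\lambda$ be the least one which is not a surjective image of $\Pow(\Pow(\rho))$. Fix a surjection $F:Y\times\eta\to\lambda^\omega$, and put
\[
c_\xi=\bigcup_{v\in Y}\ran F(v,\xi)\qquad(\xi<\eta).
\]
Each $c_\xi$ has order type less than $\rho$. Every countable $\sigma\subseteq\lambda$ is contained in some $c_\xi$; let $\xi(\sigma)$ be the least such index. Fix a countably complete fine ultrafilter $\mu$ on $\Pow_{\omega_1}(\lambda)$, and trees $T,S$ witnessing that $A$ is $\lambda$-universally Baire.

Let $N$ be the class of sets hereditarily definable from ordinals and the single parameter $(T,S,\langle c_\xi:\xi<\eta\rangle,\mu)$. It is a model of ZFC containing $T$, $S$, and every $c_\xi$. Put $\kappa=(\rho^+)^N$ and $\lambda'=(2^{2^{<\kappa}})^N$. As $\lambda'$ is a surjective image of $\Pow(\Pow(\rho))$, we have $\lambda'<\lambda$. The set
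\[
U=\bigl\{E\in\Pow([\lambda']^{<\kappa})^N:\ \{\sigma:c_{\xi(\sigma)}\cap\lambda'\in E\}\in\mu\bigr\}
\]
belongs to $N$, and is a countably complete fine ultrafilter there. So Choose wins $\mathcal G(\kappa,\lambda')$ in $N$.

Every filter generic over $V$ for $\Col(\omega,\lambda)$ is generic over $N$. By absoluteness of well-foundedness, $T$ and $S$ therefore witness in $N$ that $p[T]$ is $\lambda$-universally Baire, and hence $\lambda'$-universally Baire. By Theorem~\ref{thm:main}, one of the players has a winning strategy for $p[T]$ in $N$. Suppose it is I. The subtree of $S$ consisting of the nodes whose first coordinate follows the strategy has a rank function in $N$. So it has no branch in $V$, and the strategy wins in $V$. If the player is II, use $T$ instead.

Now assume that $\omega_1$ is supercompact. It remains to give the standard argument that a set $A$ with $A=p[T]$ and $\R\setminus A=p[S]$ is universally Baire. By \cite[Theorem 1]{IT}, DC holds and $\omega_1$ does not inject into the reals. Fix an uncountable $\lambda$ and a normal fine measure $\mu$ on $\Pow_{\omega_1}(\lambda)$. Let $T^*,S^*$ be the ultrapowers of $T,S$ by $\mu$.

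A $\Col(\omega,\lambda)$-name for a real may be given as a set $\tau\subseteq\lambda^{<\omega}\times\omega\times\omega$. For countable $\sigma\subseteq\lambda$, let $\tau_\sigma$ be the image of $\tau\cap(\sigma^{<\omega}\times\omega\times\omega)$ under the collapse of $\sigma$. The model $L[T,S,\tau_\sigma]$ has only countably many subsets of $\Col(\omega,\otp\sigma)$, so $V$ contains generic filters over it through every condition. Hence it satisfies that this forcing makes $p[T]$ and $p[S]$ complementary.

The ultraproduct of these models is well-founded by DC, and it satisfies \L o\'s's theorem because the models have uniformly definable well-orders. By normality it is $L[T^*,S^*,\tau]$, and $\sigma\mapsto\otp\sigma$ represents $\lambda$. So the real named by $\tau$ is forced to lie in exactly one of $p[T^*]$ and $p[S^*]$. The trees $T^*,S^*$ do not depend on $\tau$. Since $p[T]\subseteq p[T^*]$ and $p[S]\subseteq p[S^*]$, we also have $p[T^*]=A$. Thus $A$ is $\lambda$-universally Baire.
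\end{proof}

\begin{remark}[Why a strategy is needed]
If $\kappa>2^{\aleph_0}$, then for any one sequence $\langle f_k:k<\omega\rangle$ a counting argument gives numbers $n_k$ satisfying Choose's winning condition. This does not suffice. In \eqref{eq:Q} the function $f_k$ is built from response functions, which are themselves built from earlier answers of Choose. The recursion is well-founded only because each answer is given before the later functions are seen.
\end{remark}

\begin{remark}[Where choice is used]\label{rem:choice}
The essential use of choice is the selection of one realization $e(r)$ for each state. This selection must not depend on which indices will later be inspected, since the code $C'$ of Step~1 sits at an index unknown to the receiver. In Theorem~\ref{thm:zf}, SVC moves the argument into an inner model where such a selection exists. We know of no substitute for it under the sole assumption that every set of reals satisfies $(\ast)$.
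\end{remark}

\begin{thebibliography}{99}

\bibitem{BM} J. Bagaria and M. Magidor, \emph{On $\omega_1$-strongly compact cardinals}, J. Symbolic Logic 79 (2014), 266--278.

\bibitem{Blass} A. Blass, \emph{Injectivity, projectivity, and the axiom of choice}, Trans. Amer. Math. Soc. 255 (1979), 31--59.

\bibitem{FMW} Q. Feng, M. Magidor, and W. H. Woodin, \emph{Universally Baire sets of reals}, in: Set Theory of the Continuum, MSRI Publ. 26, Springer, 1992, 203--242.

\bibitem{Guo} Z. Guo, \emph{A topological characterization of universally Baire sets in ZF}, arXiv:2611.38090.

\bibitem{IT} D. Ikegami and N. Trang, \emph{On supercompactness of $\omega_1$}, arXiv:1904.01815.

\bibitem{Jech} T. Jech, \emph{More game-theoretic properties of Boolean algebras}, Ann. Pure Appl. Logic 26 (1984), 11--29.

\bibitem{JSSS} R. Jensen, E. Schimmerling, R. Schindler, and J. Steel, \emph{Stacking mice}, J. Symbolic Logic 74 (2009), 315--335.

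\bibitem{Koenig} B. K\"onig, \emph{Generic compactness reformulated}, Arch. Math. Logic 43 (2004), 311--326.

\bibitem{LSW} P. B. Larson, G. Sargsyan, and T. Wilson, \emph{A model of the Axiom of Determinacy in which every set of reals is universally Baire}, Forum Math. Sigma 13 (2025).

\bibitem{MS} D. A. Martin and J. R. Steel, \emph{A proof of projective determinacy}, J. Amer. Math. Soc. 2 (1989), 71--125.

\bibitem{Neeman} I. Neeman, \emph{Determinacy in $L(\mathbb R)$}, in: Handbook of Set Theory, Springer, 2010, 1877--1950.

\bibitem{Steel} J. R. Steel, \emph{PFA implies $\mathrm{AD}^{L(\mathbb R)}$}, J. Symbolic Logic 70 (2005), 1255--1296.

\end{thebibliography}

\end{document}
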